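\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{ex}[thm]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\oc}{\hat{\mathbb C}}
\newcommand{\e}{\varepsilon}
\newcommand{\Hm}{\mathrm H}
\newcommand{\Pm}{\mathrm P}
\DeclareMathOperator{\Comp}{Comp}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\HD}{HD}
\newcommand{\BD}{\overline{\mathrm{BD}}}

\begin{document}

\title[Geometric measures on Collet--Eckmann Julia sets]
{Geometric Measures on Julia Sets of Topological Collet--Eckmann Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
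We study rational maps that satisfy the topological Collet--Eckmann condition and whose Julia set $J$ is not the whole sphere. Let $h$ be the Hausdorff dimension of $J$. We prove that the $h$-dimensional packing measure of $J$ is always positive and finite, and that after normalization it is the conformal measure. We also construct an exact Hausdorff gauge for $J$, which exceeds $r^h$ by at most a power of $\log\log(1/r)$. Finally, we show that four properties are equivalent: the $h$-dimensional Hausdorff measure of $J$ is positive, $J$ is Ahlfors regular, $J$ is porous, and the map is semi-hyperbolic. Thus a typical non-hyperbolic Collet--Eckmann quadratic Julia set has zero Hausdorff measure, but positive and finite packing measure, in its own dimension.
\end{abstract}
\maketitle

\section{Introduction}

Our notation is close to that of \cite{SU}. Let $f:\oc\to\oc$ be a rational map of degree $d\ge2$. Its Fatou set is the largest open set on which the iterates $f^n$ form a normal family, and the complement $J=J(f)$ is its Julia set. We always assume that $J\ne\oc$, and we choose the coordinate so that $J\subset\C$. Distances and derivatives are Euclidean. A Borel probability measure $m$ on $J$ is $t$-conformal if
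$$
m(f(A))=\int_A|f'|^t\,dm
$$
for each Borel set $A\subset J$ on which $f$ is injective.

Sullivan \cite{Su} introduced these measures into the iteration of rational maps. He showed that for a hyperbolic map the conformal measure of exponent $h=\HD(J)$ is the normalized Hausdorff measure $\Hm^h$. It has since been a basic problem to decide, for a given class of maps, whether the conformal measure is a Hausdorff measure or a packing measure; see the survey \cite{U2}. Denker and Urba\'nski solved it for subexpanding and for parabolic maps (\cite{DU1,DU2}), and Urba\'nski for all maps with no recurrent critical point in $J$ (\cite{U1}). Sumi and Urba\'nski \cite{SU} treated semi-hyperbolic rational semigroups with the nice open set condition. All of these works rest on non-recurrence, which bounds the degrees of pullbacks of small balls.

The best understood maps with recurrent critical points are the Collet--Eckmann maps and, more generally, the topological Collet--Eckmann (TCE) maps. Unlike the non-recurrent maps, they are typical among non-hyperbolic polynomials in several senses (\cite{AM,DF,GSw,Sm}). Following work of Przytycki \cite{P2} and of Graczyk and Smirnov \cite{GS}, Przytycki and Rivera-Letelier \cite{PRL} proved that a TCE map has a unique $h$-conformal measure $m$. The sharpest uniform estimates known to us in the presence of recurrence are
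$$
r^{h+\e}\le m(B(x,r))\le r^{h-\e}\qquad(x\in J,\ r\le r(\e)).
$$
They were obtained under backward contraction hypotheses by Li and Shen \cite{LS} and by Rivera-Letelier and Shen \cite{RS}. Such bounds determine the dimensions of $J$, but not its measures. To our knowledge, it was not known for any TCE map with a recurrent critical point in $J\neq\oc$ whether $\Hm^h(J)$ is positive, or whether the packing measure $\Pm^h(J)$ is finite.

In this paper we solve the problem for the whole TCE class. The packing measure $\Pm^h(J)$ is always positive and finite. The Hausdorff measure $\Hm^h(J)$ vanishes as soon as one critical point in $J$ is recurrent. Nevertheless $m$ is always a Hausdorff measure for a slightly larger gauge.

The method has a parallel in the essential families of \cite{SU}. There, a ball is analysed through a stopped family of inverse branches, the size of the family is bounded by a count of planar area, and estimates of the conformal measure are carried across critical points. Our area count gives a lower bound instead. If a ball cannot be sent to the unit scale with bounded degree, then a set of substantial area lies very close to $J$, so the ball contains many disjoint smaller balls centered in $J$ (Lemma~\ref{l:area} and Proposition~\ref{p:shrink}). Since $J$ has box dimension less than $2$, passing to these balls loses nothing. Repeating the step gives an essential family inside every ball, with no assumption on recurrence. The radii in Proposition~\ref{p:shrink} are a form of Przytycki's shrinking neighborhoods \cite{P2}. Logarithmic derivatives have been used in a related way to find many discs meeting a transcendental Julia set (\cite{Be}).

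The second half of the paper concerns upper bounds. We carry estimates across critical points as in \cite{U1,SU}, but only over stretches of time in which the degree stays bounded. The essential families then spread copies of the densest balls throughout $J$. The final covering argument follows the pattern familiar from the exact Hausdorff measure of Brownian paths (\cite{T}).

We also obtain a geometric characterization of semi-hyperbolicity. For maps with a completely invariant attracting basin, semi-hyperbolicity is equivalent to the John property of that basin (\cite{CJY,RL}), and the proof in \cite{RL} already uses porosity to rule out recurrence. Question~1 of \cite{RL} asks whether a polynomial with boundary porous filled Julia set must be semi-hyperbolic. Theorem~\ref{t:main}(e) gives a positive answer for TCE polynomials. We do not settle that question outside the TCE class.

We need some notation to state the results. We write $B(x,r)$ for an open ball and $B(A,r)$ for the open $r$-neighborhood of a set $A$. Planar Lebesgue measure is $l_2$, and upper box dimension is $\BD$. The set of critical points of $f$ \emph{that lie in} $J$ is denoted by $\Crit$. For a holomorphic map $F$, we let $\Comp(x,F,r)$ be the component of $F^{-1}(B(F(x),r))$ containing $x$.

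\begin{dfn}\label{d:tce}
The map $f$ is TCE if there are $\lambda>1$ and $r>0$ such that $\Comp(x,f^n,r)$ has spherical diameter at most $\lambda^{-n}$ for all $x\in J$ and $n\ge1$. It is semi-hyperbolic if there are $N\geq1$ and $r>0$ such that $f^n$ has degree at most $N$ on $\Comp(x,f^n,r)$ for all $x\in J$ and $n\ge1$.
\end{dfn}

This is one of the equivalent forms of the TCE condition given in \cite{PRS}. Collet--Eckmann maps and semi-hyperbolic maps are TCE, and TCE maps have no parabolic cycles. A map without parabolic cycles is semi-hyperbolic if and only if no point of $\Crit$ is recurrent (\cite{CJY,Y}).

\begin{dfn}
A compact set $X\subset\C$ is Ahlfors regular if it carries a measure $\nu$ such that, for some $C,t>0$, we have $C^{-1}r^t\le\nu(B(x,r))\le Cr^t$ whenever $x\in X$ and $0<r\le1$. It is porous if, for some $\xi>0$, each such ball contains a ball of radius $\xi r$ disjoint from $X$.
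\end{dfn}

\begin{dfn}\label{d:gauge}
Let $m$ be the $h$-conformal measure of a TCE map. For $\rho>0$ and $0<r\le1/e$ put
$$
\Theta(\rho)=\sup\left\{\frac{m(B(x,s))}{s^h}:x\in J,\ s\ge\rho\right\},
\qquad
g(r)=r^h\,\Theta\left(\frac1{\log(1/r)}\right).
$$
\end{dfn}

Our main theorem reads as follows.

\begin{thm}[see Theorem~\ref{t:pack}, Corollary~\ref{c:theta}, Theorem~\ref{t:haus} and Theorem~\ref{t:char}]\label{t:main}
Let $f$ be a TCE rational map with Julia set $J\subset\C$. Let $h=\HD(J)$ and let $m$ be the $h$-conformal measure. There are $C,\kappa\geq1$ for which the following statements hold.
\begin{itemize}
\item[(a)] For all $x\in J$ and $0<r\le1/e$,
$$
C^{-1}r^h\le m(B(x,r))\le Cr^h(\log(1/r))^\kappa.
$$
\item[(b)] $0<\Pm^h(J)<\infty$, and $m=\Pm^h|_J/\Pm^h(J)$.
\item[(c)] $g$ is a gauge function, and $C^{-1}r^h\le g(r)\le Cr^h(\log\log(1/r))^\kappa$ for small $r$.
\item[(d)] $0<\Hm^g(J)<\infty$, and $m=\Hm^g|_J/\Hm^g(J)$.
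\item[(e)] The following conditions are equivalent: {\rm(1)} $f$ is semi-hyperbolic; {\rm(2)} $\Hm^h(J)>0$; {\rm(3)} $J$ is Ahlfors regular; {\rm(4)} $J$ is porous.
\end{itemize}
In particular, if a critical point in $J$ is recurrent, then $\Hm^h(J)=0$ and $J$ has Assouad dimension $2$.
\end{thm}

The gauge $g$ is not given in closed form, but by (b) it depends only on the set $J$. Sections~\ref{s:pre}--\ref{s:haus} contain the proof of the theorem. Section~\ref{s:ex} applies it to typical polynomials. There we also show that, for almost every non-hyperbolic real quadratic polynomial, $g(r)/r^h$ tends to infinity more slowly than every iterated logarithm.

\section{Preliminaries}\label{s:pre}

\subsection{Distortion}

Let $K$ be the Koebe constant: if $F$ is univalent on $B(x,2r)$, then $|F'(z)|\le K|F'(w)|$ for $z,w\in B(x,r)$. The next two lemmas are standard. The proof of the first follows \cite[Lemma 2.1]{PR}. Put
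$$
L_N=(128N)^N.
$$

\begin{lem}\label{l:blaschke}
Let $W\subset\C$ be a bounded simply connected domain, let $x\in W$, and let $F:W\to B(F(x),s')$ be a proper holomorphic map of degree at most $N$. Suppose that $s>0$ and $u=(s/s')^{1/N}\le1/(4N)$. Put $D=\diam\Comp(x,F,s)$. Then
$$
B\bigl(x,D/(64Nu)\bigr)\subset W.
$$
In particular, if $s'=L_Ns$, then $B(x,2D)\subset W$.
\end{lem}

\begin{proof}
Let $\varphi:B(0,1)\to W$ be conformal with $\varphi(0)=x$. Then $(F\circ\varphi-F(x))/s'$ is a Blaschke product with at most $N$ factors. Wherever its modulus is below $u^N$, some factor has modulus below $u$. So the connected set $\varphi^{-1}(\Comp(x,F,s))$ is covered by at most $N$ pseudo-hyperbolic balls of radius $u$. It contains $0$, and hence lies in $\{|z|\le2Nu\}$. Koebe's growth theorem gives $D\le16Nu|\varphi'(0)|$, and the one-quarter theorem finishes the proof.
\end{proof}

\begin{lem}\label{l:normal}
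For every $L\ge1$ there are $N_1\ge1$ and $c_0\in(0,1/2)$ with the following property. Let $\psi$ be holomorphic on $B(0,4)$, with $|\psi|\le L$, $\psi(0)=0$ and $\max_{|z|\le1}|\psi(z)|=1$. Then $\psi'$ has at most $N_1$ zeros in $B(0,3)$. Moreover, if $|z|\le1$, $0<u\le1$, and $\psi'$ has no zero in $B(z,u)$, then
$$
|\psi'(z)|\ge c_0u^{N_1}
\quad\text{and}\quad
\left|\frac{\psi'(w)}{\psi'(z)}-1\right|\le\frac12\ \text{ for } w\in B(z,c_0u).
$$
\end{lem}

\begin{proof}
We have $|\psi'|\le2L$ on $\{|z|\le7/2\}$ and $\max_{|z|\le1}|\psi'|\ge1$. The derivatives thus form a normal family with no vanishing limit function, and Hurwitz's theorem gives $N_1$, with zeros counted with multiplicity.

Write $\psi'(z)=q(z)\prod_i(z-z_i)$, where the $z_i$ are the zeros in $B(0,3)$. By the maximum principle $|q|\le2^{N_1+1}L$ on $B(0,7/2)$, while $\max_{|z|\le1}|q|\ge4^{-N_1}$. Harnack's inequality for $\log(2^{N_1+1}L/|q|)$ on $B(0,3)$ bounds $1/|q|$ and $|q'/q|$ on $B(0,2)$ in terms of $L$. This gives the first estimate. It also bounds $u|\psi''/\psi'|$ on $B(z,u/2)$, which gives the second.
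\end{proof}

\subsection{Hausdorff and Packing Measures; Porosity}

A gauge function is a positive, continuous, non-decreasing function $\phi$ on an interval $(0,r_0]$ with $\phi(0+)=0$. The Hausdorff measure $\Hm^\phi(A)$ is the limit, as $\e\to0$, of the infimum of $\sum_i\phi(\diam A_i)$ over countable covers of $A$ by sets of diameter at most $\e$. Items (a) and (b) below follow from the density theorem for packing measure \cite[Theorem 6.11]{Ma}. Item (c) is the mass distribution principle.

\begin{fact}\label{f:density}
Let $\nu$ be a Borel probability measure on a compact set $X\subset\C$, and let $t>0$.
\begin{itemize}
\item[(a)] If $\inf_{x\in X}\liminf_{r\to0}\nu(B(x,r))/r^t>0$, then $\Pm^t(X)<\infty$.
\item[(b)] If $\liminf_{r\to0}\nu(B(x,r))/r^t<\infty$ for $\nu$-a.e.\ $x$, then $\Pm^t(X)>0$.
\item[(c)] If $\phi$ is a gauge function with $\phi(2r)/\phi(r)$ bounded, and if $\limsup_{r\to0}\nu(B(x,r))/\phi(r)<\infty$ for $\nu$-a.e.\ $x$, then $\Hm^\phi(X)>0$.
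\end{itemize}
\end{fact}

\begin{fact}[{\cite[Theorem 5.2]{Lu}}]\label{f:porous}
A compact set $X\subset\C$ is porous if and only if its Assouad dimension is less than $2$. The latter means that there are $t\in(0,2)$ and $C\geq1$ such that every ball of radius $R$ contains at most $C(R/R')^t$ disjoint balls of radius $R'\le R$ centered in $X$.
\end{fact}

\section{Basic Properties of Topological Collet--Eckmann Maps}

The following hypothesis is in force from now on.

\medskip
\noindent{\bf Assumption ($\ast$):} $f$ is a TCE rational map of degree $d\ge2$, its Julia set $J$ lies in $\C$, and $h=\HD(J)$.
\medskip

The letter $C$ denotes positive constants that may change from line to line. These constants, and the thresholds implicit in the word ``small'', depend only on $f$ and on parameters that have been fixed. We use three known results.

\begin{thm}\label{t:known}
Under Assumption {\rm(}$\ast${\rm)} the following hold.
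\begin{itemize}
\item[(a)] {\rm(\cite[Theorem A]{PRL})} There is exactly one $h$-conformal measure $m$, and it has no atoms. For $m$-a.e.\ $x$ there is $\rho>0$ such that $f^n$ is univalent on $\Comp(x,f^n,\rho)$ for infinitely many $n$.
\item[(b)] {\rm(\cite{PR,PU})} $\BD(J)<2$.
\item[(c)] {\rm(\cite{MR})} $J$ is uniformly perfect. In particular $h>0$.
\end{itemize}
\end{thm}

Item (a) is stated in \cite{PRL} for the spherical metric. The two versions of $m$ differ by a density proportional to $(1+|z|^2)^h$. We regard $m$ as a measure on $\oc$. Since $J$ is completely invariant, every Borel set $A$ satisfies
\begin{equation}\label{e:conf}
m(f^n(A))\le\int_A|(f^n)'|^h\,dm,
\end{equation}
with equality if $f^n$ is injective on $A$. Each open set meeting $J$ has an iterated image containing $J$. Hence $m$ has full support in $J$, and $\inf_{x\in J}m(B(x,r))>0$ for every $r>0$.

As $r\to0$, the sets $\Comp(x,f^n,r)$ become small uniformly in $x\in J$ and $n\geq0$. For large $n$ this follows from Definition~\ref{d:tce}, and for each fixed $n$ it holds because $f^n$ is a branched covering. We may therefore fix $0<\alpha\le\beta$ and $0<\delta<1/4$ such that, for all $x\in J$ and $n\ge0$:
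\begin{itemize}
\item[(tce1)] $\diam\Comp(x,f^n,\delta)\le e^{-\alpha n}$.
\item[(tce2)] $|f(z)-f(x)|\le e^\beta|z-x|$ whenever $|z-x|\le\delta$.
\item[(tce3)] $\Comp(x,f^n,\delta)$ contains at most one critical value of $f$, and no critical point of $f$ outside $J$.
\end{itemize}
Let $s\le\delta$ and $W_j=\Comp(f^j(x),f^{n-j},s)$ for $0\le j\le n$. By (tce3) and downward induction, each $W_j$ is simply connected, and $f:W_j\to W_{j+1}$ is univalent unless $W_j$ meets $\Crit$.

We measure forward images of balls by
$$
M_n(x,r)=\sup\{|f^n(z)-f^n(x)|:z\in B(x,r)\}\in(0,\infty].
$$
Since $f^n$ is open, $M_n(x,r)\le s$ implies $B(x,r)\subset\Comp(x,f^n,s)$.

\begin{lem}\label{l:basic}
Let $x\in J$ and $n\ge0$.
\begin{itemize}
\item[(a)] If $M_n(x,r)\le\delta$, then $M_{n-k}(x,r)\le e^{-\alpha k}$ for $0\le k\le n$. In particular $r\le e^{-\alpha n}$.
\item[(b)] If $M_n(x,r)\le\delta$, then $M_{n+1}(x,r)\le e^\beta M_n(x,r)$.
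\item[(c)] If $s\le\delta$, then $\diam\Comp(x,f^n,s)\le e^\alpha(s/\delta)^{\alpha/\beta}$.
\end{itemize}
\end{lem}

\begin{proof}
Items (a) and (b) follow from (tce1) and (tce2). For (c), put $k=\lfloor\beta^{-1}\log(\delta/s)\rfloor$. By (b), $\Comp(x,f^n,s)\subset\Comp(x,f^{n+k},\delta)$, and (tce1) applies.
\end{proof}

The next lemma is taken from \cite[Section 3]{PRL}, and its first step from \cite[Lemma 1]{P1}. We recall the proof because Section~\ref{s:ex} refers to it.

\begin{lem}\label{l:window}
For every $\Gamma>0$ there is $N\geq1$ such that, for all small $s$, all $x\in J$ and all $n\le\Gamma\log(1/s)$, the degree of $f^n$ on $\Comp(x,f^n,s)$ is at most $N$.
\end{lem}

\begin{proof}
Let $c\in\Crit$, $k\ge1$ and $u=|f^k(c)-c|$. Then $u>0$, and $M_1(c,2u)\le Cu^2$ when $u$ is small. If $ue^{\beta k}$ were small enough, Lemma~\ref{l:basic}(b) would give $M_k(c,2u)\le u$. Then $f^k$ would map $B(c,2u)$ into itself, which is impossible for $c\in J$. Thus $|f^k(c)-c|\ge C^{-1}e^{-\beta k}$.

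Let $W_j=\Comp(f^j(x),f^{n-j},s)$. If $c\in W_i\cap W_j$ with $i<j$, then
\begin{equation}\label{e:return}
|f^{j-i}(c)-c|\le\diam W_j\le e^\alpha(s/\delta)^{\alpha/\beta},
\end{equation}
so $j-i\ge C^{-1}\log(1/s)$. Hence only boundedly many of the $W_j$ meet $\Crit$.
\end{proof}

Uniform perfectness enters through the following estimate.

\begin{lem}\label{l:up}
There is $A\geq1$ such that, whenever $\dist(f^n(z),J)\le\delta$,
$$
\dist(z,J)\,|(f^n)'(z)|\le A\dist(f^n(z),J).
$$
\end{lem}

\begin{proof}
We may assume that $z\notin J$. Let $U$ be the Fatou component containing $w=f^n(z)$. By Theorem~\ref{t:known}(c) and \cite{BP}, the hyperbolic density of $U$ at $w$ is at least $1/(C\dist(w,J))$, where $C$ does not depend on $U$. Apply the Schwarz--Pick lemma to $f^n:B(z,\dist(z,J))\to U$.
\end{proof}

\section{Crowded Balls and Essential Families}

In this section we show that a small ball centered in $J$ either reaches the unit scale with bounded degree or contains many smaller balls centered in $J$. We begin by naming the second alternative.

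\begin{dfn}
Let $t\in(0,2)$ and $Q\ge1$. A ball $B(x,R)$ with $x\in J$ is $(t,Q)$-crowded if it contains $q$ disjoint balls centered in $J$, of a common radius $R'\le R/2$, such that $q(R'/R)^t\ge Q$.
\end{dfn}

The following area count is the main tool of the paper.

\begin{lem}\label{l:area}
For every $t\in(0,2)$ and $Q\ge1$ there are $p,\Delta\geq1$ with the following property. If $x\in J$, $r>0$, $n\ge0$, $1\le a<b\le2$,
$$
M_n(x,br)\le\delta
\quad\text{and}\quad
(b-a)^p\log\frac{M_n(x,ar)}{M_n(x,r)}\ge\Delta,
$$
then $B(x,2r)$ is $(t,Q)$-crowded.
\end{lem}

\begin{proof}
Put $p=2+6/(2-t)$. The function
$$
v(z)=\log^+\frac{|f^n(x+rz)-f^n(x)|}{M_n(x,r)},\qquad |z|<b,
$$
is bounded, non-negative, locally Lipschitz and subharmonic, and it vanishes on $B(0,1)$. Let $V(s)=\max_{|z|\le s}v(z)$. Choose $s\in[a,b)$ maximizing $(b-s)^pV(s)$, and put $\e=(b-s)/3$, $V=V(s)$ and $D=B(0,s+\e)$. Comparison with the values at $a$ and at $s+2\e$ gives
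\begin{equation}\label{e:pick}
\e^pV\ge3^{-p}\Delta,\qquad V(s+2\e)\le3^pV.
\end{equation}

Caccioppoli's inequality says that $\int\chi^2|\nabla v|^2\,dl_2\le4\int v^2|\nabla\chi|^2\,dl_2$ for compactly supported Lipschitz functions $\chi$. Take $\chi=1$ on $D$ and $\chi=0$ outside $B(0,s+2\e)$, with $|\nabla\chi|\le1/\e$. Then
\begin{equation}\label{e:L2}
\int_D|\nabla v|^2\,dl_2\le16\pi\,9^pV^2\e^{-2}.
\end{equation}
The sub-mean value inequality, at a point of $\{|z|\le s\}$ where $v=V$, gives $\int_Dv\,dl_2\ge\pi\e^2V$. Integrating along radii from the unit circle, where $v=0$, gives $\int_Dv\,dl_2\le2\int_D|\nabla v|\,dl_2$. Therefore
\begin{equation}\label{e:L1}
\int_D|\nabla v|\,dl_2\ge\pi\e^2V/2.
\end{equation}
Let
$$
E=\{z\in D:v(z)>0,\ |\nabla v(z)|\ge\e^2V/16\}.
$$
Since $l_2(D)\le4\pi$ and $\nabla v=0$ almost everywhere on $\{v=0\}$, the set $D\setminus E$ contributes at most $\pi\e^2V/4$ to \eqref{e:L1}. The Cauchy--Schwarz inequality and \eqref{e:L2} now yield
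\begin{equation}\label{e:E}
l_2(E)\ge\frac{(\pi\e^2V/4)^2}{16\pi\,9^pV^2\e^{-2}}=\frac{\pi\e^6}{256\cdot9^p}.
\end{equation}

For $z\in E$ we have
$$
|\nabla v(z)|=\frac{r\,|(f^n)'(x+rz)|}{|f^n(x+rz)-f^n(x)|}.
$$
As $f^n(x)\in J$, Lemma~\ref{l:up} gives
$$
\dist(x+rz,J)\le\sigma r,\qquad\text{where }\ \sigma=\frac{16A}{\e^2V}.
$$
Since $p\ge3$, it follows from \eqref{e:pick} that $\sigma\le\e$ once $\Delta\ge16A\,3^p$.

Choose a maximal $2\sigma$-separated subset $\{w_1,\dots,w_q\}$ of the set
$$
\{w:x+rw\in J,\ \dist(w,E)\le\sigma\}.
$$
The balls $B(x+rw_i,\sigma r)$ are disjoint, are centered in $J$, and lie in $B(x,br)$. The balls $B(w_i,3\sigma)$ cover $E$, so $9\pi\sigma^2q\ge l_2(E)$. By \eqref{e:E}, the choice of $p$, and \eqref{e:pick},
$$
q(\sigma/2)^t\ge C^{-1}\e^6(\e^2V)^{2-t}=C^{-1}(\e^pV)^{2-t}\ge C^{-1}(3^{-p}\Delta)^{2-t},
$$
where $C$ depends only on $A$ and $t$. The right-hand side is at least $Q$ when $\Delta$ is large.
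\end{proof}

Next we combine this lemma with exponential shrinking.

\begin{prop}\label{p:shrink}
For every $t\in(0,2)$ and $Q\ge1$ there is an integer $k_0\geq1$ with the following property. If $x\in J$, $n\ge k_0$, $M_n(x,r)\le\delta$, and $B(x,2r)$ is not $(t,Q)$-crowded, then
$$
M_{n-k_0}(x,3r/2)\le\delta.
$$
\end{prop}

\begin{proof}
Let $p$ and $\Delta$ come from Lemma~\ref{l:area}. Put $\gamma=\alpha/(4\beta)$ and, for $j\ge0$,
$$
k_{j+1}=\lfloor(1+\gamma)k_j\rfloor,\qquad a_j=2-\frac1{j+2}.
$$
If $k_0\ge2/\gamma$, then $k_j\ge(1+\gamma/2)^jk_0$. So we can choose $k_0\geq2/\gamma$ such that
\begin{equation}\label{e:k0}
e^{-\alpha k_0/4}\le\delta
\quad\text{and}\quad
(a_{j+1}-a_j)^p\,\alpha k_j/2\ge\Delta\ \text{ for all } j\ge0.
\end{equation}
Let $l$ be the largest index with $k_l\le n$. We prove by downward induction that
\begin{equation}\label{e:ind}
M_{n-k_j}(x,a_jr)\le e^{-\alpha k_j/2},\qquad 0\le j\le l.
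\end{equation}
The case $j=0$ gives the proposition.

We have $r\le e^{-\alpha k_l}$ and $n-k_l\le\gamma k_l$. Repeated use of Lemma~\ref{l:basic}(b) gives
$$
M_{n-k_l}(x,2r)\le2e^{-3\alpha k_l/4}\le e^{-\alpha k_l/2}.
$$
Thus \eqref{e:ind} holds for $j=l$.

Suppose that it holds for $j+1$. Since $0\le k_{j+1}-k_j\le\gamma k_j$, the same lemma gives
$$
M_{n-k_j}(x,a_{j+1}r)\le e^{-\alpha k_j/4}\le\delta.
$$
Also $M_{n-k_j}(x,r)\le e^{-\alpha k_j}$ by Lemma~\ref{l:basic}(a). If \eqref{e:ind} failed for $j$, we would have
$$
\log\frac{M_{n-k_j}(x,a_jr)}{M_{n-k_j}(x,r)}\ge\frac{\alpha k_j}2.
$$
By \eqref{e:k0} and Lemma~\ref{l:area}, with $a=a_j$ and $b=a_{j+1}$, the ball $B(x,2r)$ would be $(t,Q)$-crowded. This contradicts the hypothesis.
\end{proof}

We now name the first alternative.

\begin{dfn}
Let $0<\tau\le\delta$ and $N_0\ge1$. A ball $B(x,R)$ with $x\in J$ is $(\tau,N_0)$-essential, with time $\ell\ge0$, if the following two conditions hold.
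\begin{itemize}
\item[(ess1)] $f^\ell$ has no pole in $B(x,R/2)$, and $|(f^\ell)'|\le1/R$ there.
\item[(ess2)] $\Comp(x,f^\ell,\tau)\subset B(x,R/2)$, and $f^\ell$ has degree at most $N_0$ on this component.
\end{itemize}
An essential family is a finite family of disjoint essential balls.
\end{dfn}

\begin{cor}\label{c:dich}
Let $t$, $Q$ and $k_0$ be as in Proposition~\ref{p:shrink}. There are $\tau$, $N_0$ and $R_0\in(0,1)$ such that the following hold whenever $x\in J$ and $B(x,2r)$ is not $(t,Q)$-crowded.
\begin{itemize}
\item[(a)] If $n\ge k_0$ and $e^{-\beta}\delta\le M_n(x,r)\le\delta$, then $B(x,2r)$ is $(\tau,N_0)$-essential with time $n-k_0$.
\item[(b)] If $2r\le R_0$, then $B(x,2r)$ is $(\tau,N_0)$-essential.
\end{itemize}
\end{cor}

\begin{proof}
(a) Put $\ell=n-k_0$ and $\psi(z)=f^\ell(x+rz)-f^\ell(x)$. By Proposition~\ref{p:shrink} and Lemma~\ref{l:basic}(b), $\psi$ belongs to the family $\mathcal K$ of holomorphic functions on $B(0,3/2)$ that satisfy
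$$
\psi(0)=0,\qquad|\psi|\le\delta,\qquad\max_{|z|\le1}|\psi(z)|\ge e^{-\beta(k_0+1)}\delta.
$$
Cauchy's estimate gives $|\psi'|\le2\delta\le1/2$ on $B(0,1)$, which is (ess1).

The family $\mathcal K$ is compact and contains no constant function. For $\psi_0\in\mathcal K$, choose a circle $|z|=u<1$ free of zeros of $\psi_0$. The functions near $\psi_0$ are uniformly bounded away from $0$ on this circle, and they have as many zeros inside it as $\psi_0$ does. A finite subcover of $\mathcal K$ gives $\tau$ and $N_0$ for which (ess2) holds.

(b) Put $R_0=2e^{-\beta k_0}\delta$. By Lemma~\ref{l:basic}, there is a largest $n$ with $M_n(x,r)\le\delta$, and it satisfies the hypotheses of (a).
\end{proof}

Using Theorem~\ref{t:known}(b), we now fix $t\in(\BD(J),2)$. Note that $t>h$. We take $\tau$, $N_0$ and $R_0$ from Corollary~\ref{c:dich} with $Q=1$, and ``essential'' will refer to these constants.

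\begin{prop}\label{p:family}
Every ball $B(x,R)$ with $x\in J$ and $R\le R_0$ contains an essential family whose radii $R_i$ satisfy $\sum_iR_i^t\ge R^t/2$.
\end{prop}

\begin{proof}
Let $\mathcal F_0=\{B(x,R)\}$. To obtain $\mathcal F_{k+1}$ from $\mathcal F_k$, keep the essential balls. Every other ball of $\mathcal F_k$ is $(t,1)$-crowded by Corollary~\ref{c:dich}(b), and we replace it by the smaller balls that witness this.

Each $\mathcal F_k$ is a finite family of disjoint balls centered in $J$ and contained in $B(x,R)$. The sum of the $t$-th powers of their radii is at least $R^t$. The non-essential members of $\mathcal F_k$ have radii at most $2^{-k}$.

Fix $t'\in(\BD(J),t)$. A disjoint family of balls centered in $J$, with radii in $(2^{-j-1},2^{-j}]$, has at most $C2^{jt'}$ members. So the non-essential members of $\mathcal F_k$ contribute at most $C\sum_{j\ge k}2^{j(t'-t)}$ to the sum. This is less than $R^t/2$ for large $k$.
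\end{proof}

\section{Conformal Measure; Lower Estimates and Packing Measure}

Here we turn essential families into a lower bound for $m$. Put
$$
c_1=\inf_{y\in J}m(B(y,\tau))>0.
$$

\begin{lem}\label{l:lower}
Every ball $B(x,R)$ with $x\in J$ and $R\le R_0$ contains an essential ball whose radius $R_*$ satisfies
$$
\frac{m(B(x,R))}{R^h}\ge\frac{c_1}2\left(\frac R{R_*}\right)^{t-h}.
$$
Consequently, there is $c_2>0$ such that
\begin{equation}\label{e:lower}
m(B(x,r))\ge c_2r^h\qquad(x\in J,\ 0<r\le1).
\end{equation}
\end{lem}

\begin{proof}
By (ess1), (ess2) and \eqref{e:conf}, an essential ball of radius $R_i$ has measure at least $c_1R_i^h$. Take the family from Proposition~\ref{p:family} and let $R_*=\max_iR_i$. Then
$$
m(B(x,R))\ge c_1\sum_iR_i^h\ge c_1R_*^{h-t}\sum_iR_i^t\ge\frac{c_1}2R_*^{h-t}R^t.
$$
Since $R_*\le R$, we get \eqref{e:lower} with $c_2=c_1R_0^h/2$.
\end{proof}

This gives the first of our main results.

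\begin{thm}\label{t:pack}
Under Assumption {\rm(}$\ast${\rm)}, the bound \eqref{e:lower} holds, $0<\Pm^h(J)<\infty$, and $m=\Pm^h|_J/\Pm^h(J)$.
\end{thm}

\begin{proof}
Finiteness follows from \eqref{e:lower} and Fact~\ref{f:density}(a).

Let $x$ and $\rho\le\delta$ be as in Theorem~\ref{t:known}(a). When $f^n$ is univalent on $\Comp(x,f^n,\rho)$, put $r_n=\rho/(8|(f^n)'(x)|)$. Koebe's theorems give $B(x,r_n)\subset\Comp(x,f^n,\rho/2)$ and
$$
m(B(x,r_n))\le K^h|(f^n)'(x)|^{-h}=(8K/\rho)^hr_n^h.
$$
By (tce1), $r_n\to0$. Hence $\Pm^h(J)>0$ by Fact~\ref{f:density}(b).

The measure $\Pm^h$ has no atoms, and $J$ is completely invariant. Near a non-critical point $z\in J$, the map $f$ is bi-Lipschitz with both constants arbitrarily close to $|f'(z)|$. It follows that $\Pm^h|_J/\Pm^h(J)$ is $h$-conformal. By uniqueness it equals $m$.
\end{proof}

We shall also need the fact that an essential ball contains a copy of any small ball, with at least a fixed fraction of its density.

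\begin{lem}\label{l:copy}
There are $c_3\in(0,1)$ and $s_0>0$ with the following property. If $B(x,R)$ is essential, $y\in J$ and $0<s\le s_0$, then there are $y'\in J$ and $s'\ge c_3sR$ such that $B(y',2s')\subset B(x,R)$ and
$$
\frac{m(B(y',s'))}{(s')^h}\ge c_3\,\frac{m(B(y,s))}{s^h}.
$$
\end{lem}

\begin{proof}
Fix $k$ such that $f^k(B(w,\tau/2))\supset J$ for all $w\in J$. Put $N=N_0d^k$ and $L=L_N$. By Lemma~\ref{l:basic}(c), there is $s_0\le\delta/L$ such that $\diam\Comp(w,f^k,Ls_0)<\tau/2$ for all $w\in J$.

Let $\ell$ be the time of $B(x,R)$. Choose $w\in B(f^\ell(x),\tau/2)$ with $f^k(w)=y$, and then $y'\in\Comp(x,f^\ell,\tau)$ with $f^\ell(y')=w$. Both points lie in $J$. The set $W=\Comp(y',f^{\ell+k},Ls)$ is contained in $\Comp(x,f^\ell,\tau)$. So $W\subset B(x,R/2)$, and $f^{\ell+k}$ has degree at most $N$ on $W$.

Put $s'=\diam\Comp(y',f^{\ell+k},s)$. By Lemma~\ref{l:blaschke}, $B(y',2s')\subset W$. Cauchy's estimate then gives $|(f^{\ell+k})'|\le Ls/s'$ on $B(y',s')$. The image of this ball contains $B(y,s)$, so
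$$
m(B(y,s))\le(Ls/s')^h\,m(B(y',s')).
$$
Finally, $M_\ell(y',s')\le s'/R$ by (ess1), while $M_{\ell+k}(y',s')\ge s$. Lemma~\ref{l:basic}(b) therefore forces $s'\ge e^{-\beta k}sR$.
\end{proof}

\section{Conformal Measure; Upper Estimates}

In this section we show that $\Theta$ grows very slowly, and we estimate the measure of the points that are mapped close to $\Crit$. The function $\Theta$ is non-increasing, and its definition gives
\begin{equation}\label{e:mono}
\Theta(\rho')\le(\rho/\rho')^h\,\Theta(\rho)\qquad(0<\rho'\le\rho).
\end{equation}
In particular $\Theta$ is continuous. The first lemma adapts the annulus argument of \cite[Lemma 2.10]{SU}.

\begin{lem}\label{l:annuli}
For every $N\ge1$ there are $N_1$, $c_0$ and $C$ with the following property. Let $x\in J$ and $M=M_n(x,r)\le\delta/L_N$, and suppose that $f^n$ has degree at most $N$ on $\Comp(x,f^n,L_NM)$. Then there is a set $S\subset J$ with $\#S\le N_1$ such that the sets
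$$
G_k=\bigl\{y\in J\cap B(x,r):2^{-k}r\le\min\{r,\dist(y,S)\}<2^{1-k}r\bigr\},\qquad k\ge0,
$$
satisfy
\begin{equation}\label{e:Gk}
m(G_k)\le C\,2^{-kh}r^h\,\Theta\bigl(c_0^2\,2^{-k(N_1+1)}M\bigr).
\end{equation}
\end{lem}

\begin{proof}
Since $B(x,r)\subset\Comp(x,f^n,M)$, Lemma~\ref{l:blaschke} gives
$$
B(x,4r)\subset\Comp(x,f^n,L_NM).
$$
So Lemma~\ref{l:normal} applies to $\psi(z)=(f^n(x+rz)-f^n(x))/M$, with $L=L_N$. Let $S$ be the set of critical points of $f^n$ in $B(x,3r)$. Then $\#S\le N_1$, and $S\subset J$ by (tce3).

Let $y\in G_k$, $s=c_02^{-k}r$ and $\lambda=|(f^n)'(y)|$. Lemma~\ref{l:normal}, with $u=2^{-k}$, gives
$$
\lambda s\ge c_0^2\,2^{-k(N_1+1)}M.
$$
It also shows that $f^n$ is injective on $B(y,s)$, with $\lambda/2\le|(f^n)'|\le2\lambda$ there. Hence
$$
m(B(y,s))\le(2/\lambda)^h\,m(B(f^n(y),2\lambda s))\le4^hs^h\,\Theta(\lambda s).
$$
The set $G_k$ lies in at most $N_1$ balls of radius $2^{1-k}r$. It is therefore covered by a bounded number of the balls $B(y,s)$ with $y\in G_k$, and \eqref{e:Gk} follows.
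\end{proof}

\begin{prop}\label{p:theta}
There is $C$ such that $\Theta(\rho^2)\le C\Theta(\rho)$ for all $\rho\in(0,1]$.
\end{prop}

\begin{proof}
Let $x\in J$ and let $r$ be small. Let $n$ be the least integer for which $M=M_n(x,r)\ge r^{1/2}$. By Lemma~\ref{l:basic} it exists, and
$$
M\le e^\beta r^{1/2},\qquad n\le\alpha^{-1}\log(1/r).
$$
By Lemma~\ref{l:window}, the degree of $f^n$ on $\Comp(x,f^n,r^{1/3})$ is at most some $N$ that depends only on $f$. For small $r$ we have $L_NM\le r^{1/3}\le\delta$, so Lemma~\ref{l:annuli} applies.

Put $\xi=1/(5N_1+5)$. A point of $J\cap B(x,r)$ outside $B(S,r^{1+\xi})$ belongs to some $G_k$ with $2^{1-k}>r^\xi$. For such $k$, the argument of $\Theta$ in \eqref{e:Gk} is at least $C^{-1}r^{7/10}\ge r^{3/4}$. Summing over $k$, we see that $J\cap B(x,r)$ is covered by a set of measure at most $Cr^h\Theta(r^{3/4})$ together with at most $N_1$ balls of radius $r^{1+\xi}$ centered in $J$.

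Apply this statement to each of the new balls, and continue inductively. At stage $j$ there are at most $N_1^j$ balls, of radius $r_j=r^{(1+\xi)^j}$. The set of points that lie in a ball of every stage has upper box dimension $0$. It is thus $\Pm^h$-null, and so $m$-null by Theorem~\ref{t:pack}. Using \eqref{e:mono}, we obtain
$$
m(B(x,r))\le C\sum_{j\ge0}N_1^jr_j^h\,\Theta(r_j^{3/4})
\le Cr^h\,\Theta(r^{3/4})\sum_{j\ge0}N_1^j(r_j/r)^{h/4}.
$$
The last series is bounded uniformly for $r\le1/2$.

For radii that are not small, $m(B(x,r))/r^h$ is bounded. Hence $\Theta(\rho)\le C\Theta(\rho^{3/4})$ for all $\rho\le1$. Since $2(3/4)^3<1$, three applications of this inequality complete the proof.
\end{proof}

\begin{cor}\label{c:theta}
There is $\kappa\geq1$ such that the following hold.
\begin{itemize}
\item[(a)] $\Theta(\rho^u)\le Cu^\kappa\Theta(\rho)$ for $\rho\le1\le u$. In particular, $\Theta(r)\le C(\log(1/r))^\kappa$ for $r\le1/e$.
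\item[(b)] $g$ is a gauge function, and $g(ur)/g(r)\to u^h$ as $r\to0$, for each $u>0$. For small $r$,
$$
C^{-1}r^h\le g(r)\le Cr^h(\log\log(1/r))^\kappa.
$$
\item[(c)] Under the hypotheses of Lemma~\ref{l:annuli}, $m(B(x,r))\le Cr^h\Theta(M)$, where $C$ depends only on $f$ and $N$.
\end{itemize}
\end{cor}

\begin{proof}
For (a), apply Proposition~\ref{p:theta} $\lceil\log_2u\rceil$ times, and then take $\rho=1/e$.

For (b), put $\rho=1/\log(1/r)$, so that $g(r)=(r\log(1/r))^h\cdot\rho^h\Theta(\rho)$. The first factor increases on $(0,1/e]$, and the second is non-decreasing by \eqref{e:mono}. The limit also follows from \eqref{e:mono}, and the bounds follow from (a).

For (c), note that $M\le1/2$, so $c_0^2\,2^{-k(N_1+1)}M\ge M^{C(k+1)}$. By (a) and \eqref{e:Gk},
$$
m(G_k)\le C2^{-kh}(k+1)^\kappa r^h\Theta(M).
$$
Sum over $k$ and recall that $m(S)=0$.
\end{proof}

The next estimate is in the spirit of the $L^p$ bounds for invariant densities in \cite{RS}. We derive it directly.

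\begin{lem}\label{l:slow}
There is $\omega>0$ such that $m(f^{-n}(B(\Crit,\e)))\le C\e^\omega$ for all $n\ge0$ and $\e>0$.
\end{lem}

\begin{proof}
Denote the left-hand side by $a_n(\e)$. Let $\e$ be small and put $k=\lceil2\alpha^{-1}\log(1/\e)\rceil$. Let $c\in\Crit$, and let $W$ be a component of $f^{-n}(B(c,\sqrt\e))$. If $f^{n-j}(W)$ meets $\Crit$ for some $j$ with $k<j\le n$, then (tce1) gives
\begin{equation}\label{e:late}
W\subset f^{-(n-j)}\bigl(B(\Crit,e^{-\alpha j})\bigr).
\end{equation}

Suppose that there is no such $j$. Put $l=\min\{k,n\}$ and $Y=f^{n-l}(W)$. Then $f^{n-l}:W\to Y$ has a univalent inverse $\varphi$. By Lemma~\ref{l:window}, the degree of $f^l$ on $Y$ is at most some $N$ that depends only on $f$. So $Y\cap f^{-l}(B(c,\e))$ is a union of at most $N$ sets $Y'=\Comp(y,f^l,\e)$, where $y\in Y\cap f^{-l}(c)$.

Fix one of them, and put $s=\diam Y'$ and $s'=s\e^{-1/(3N)}$. By Lemma~\ref{l:basic}(b), $s\ge\e e^{-\beta l}\ge\e^C$. Hence $\Theta(s)\le C(\log(1/\e))^\kappa$. By Lemma~\ref{l:blaschke}, with $u=\e^{1/(2N)}$, we have $B(y,2s')\subset Y$. Koebe's theorem and \eqref{e:lower} now give
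$$
\frac{m(\varphi(Y'))}{m(W)}\le K^h\frac{m(B(y,s))}{m(B(y,s'))}\le C\,\Theta(s)\,\e^{h/(3N)}\le\e^\omega,
\qquad\omega=\frac h{4N}.
$$

For a fixed $c$, the components $W$ are disjoint. Taking \eqref{e:late} into account, we find $C_1$ and $\e_0\in(0,1)$ such that
$$
a_n(\e)\le C_1\e^\omega+\sum_{k<j\le n}a_{n-j}(e^{-\alpha j})\qquad(n\geq0,\ \e\le\e_0).
$$
Decrease $\e_0$ so that $\e_0^\omega\le(1-e^{-\alpha\omega})/2$, and put $C_2=\max\{2C_1,\e_0^{-\omega}\}$. We claim that $a_n(\e)\le C_2\e^\omega$ for all $\e$, and we argue by induction on $n$. The claim is trivial for $\e>\e_0$. For $\e\le\e_0$, the sum above is empty when $n=0$, and by the inductive hypothesis it is always at most
$$
\frac{C_2\e^{2\omega}}{1-e^{-\alpha\omega}}\le\frac{C_2\e^\omega}2.
$$
This proves the claim.
\end{proof}

\section{Hausdorff Measures}\label{s:haus}

In this section we prove that $g$ is an exact Hausdorff gauge for $J$, and then decide when it is comparable to $r^h$.

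\begin{thm}\label{t:haus}
Under Assumption {\rm(}$\ast${\rm)}, we have $0<\Hm^g(J)<\infty$ and $m=\Hm^g|_J/\Hm^g(J)$.
\end{thm}

The two inequalities are proved separately.

\begin{lem}\label{l:pos}
For $m$-a.e.\ $x$ we have $\limsup_{r\to0}m(B(x,r))/g(r)\le C$. Hence $\Hm^g(J)>0$.
\end{lem}

\begin{proof}
Put $b=3\beta/(\alpha\omega)$. For large $n$, let $E_n$ be the set of $x\in J$ such that $f^n$ is not univalent on $\Comp(x,f^n,n^{-b})$. If $x\in E_n$, then Lemma~\ref{l:basic}(c) shows that $f^j(x)\in B(\Crit,Cn^{-3/\omega})$ for some $j<n$. So $m(E_n)\le Cn^{-2}$ by Lemma~\ref{l:slow}. By the Borel--Cantelli lemma, for $m$-a.e.\ $x$ there is $n_0$ with $n_0^{-b}\le\delta$ such that $x\notin E_n$ for all $n\ge n_0$.

Fix such an $x$, and let $r$ be so small that $M_{n_0}(x,r)\le n_0^{-b}/2$. Let $n\ge n_0$ be the largest integer with $M=M_n(x,r)\le n^{-b}/2$. By Lemma~\ref{l:basic}, $n\le\alpha^{-1}\log(1/r)$, and for small $r$,
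$$
M\ge e^{-\beta}(n+1)^{-b}/2\ge(\log(1/r))^{-2b}.
$$
Since $x\notin E_n$, the map $f^n$ is injective on $B(x,r)$, with distortion at most $K$. Thus $|(f^n)'|\ge M/(Kr)$ on this ball. By Corollary~\ref{c:theta}(a),
$$
m(B(x,r))\le(Kr/M)^h\,m(B(f^n(x),M))\le K^hr^h\Theta(M)\le Cg(r).
$$
Fact~\ref{f:density}(c) gives the last assertion.
\end{proof}

\begin{lem}\label{l:fin}
$\Hm^g(J)<\infty$.
\end{lem}

\begin{proof}
By \eqref{e:lower}, $J$ can be covered by $Cr^{-h}$ balls of radius $r$. This proves the lemma when $\Theta$ is bounded. So assume that $\Theta(\rho)\to\infty$ as $\rho\to0$.

Let $\rho$ be small and put $T=\Theta(\rho)$. No constant below depends on $\rho$. We will use several times that $T\le C(\log(1/\rho))^\kappa$. Choose $y\in J$ and $s\ge\rho$ with
$$
m(B(y,s))\ge Ts^h/2.
$$
Then $s^h\le2/T$, so $s\le s_0$. Put $l=\lceil\rho^{-6}\rceil$, $r_j=\rho^{2j}$ for $1\le j\le l$, and $c_4=c_3/8$. Let
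$$
Z=\{x\in J:m(B(x,r))<c_4Tr^h\ \text{ for all } r\in[r_l,\rho]\}.
$$

We claim that for $x\in Z$ and $1\le j<l$, the ball $B(x,r_j)$ contains a ball of radius $r_{j+1}$ that is centered in $J$ and disjoint from $B(Z,r_{j+1})$. Indeed, $m(B(x,r_j))\le Tr_j^h$. So by Lemma~\ref{l:lower}, $B(x,r_j)$ contains an essential ball of radius at least $(c_1/(2T))^{1/(t-h)}r_j$. Lemma~\ref{l:copy} then gives $y'\in J$ and $s'$ such that $B(y',2s')\subset B(x,r_j)$,
$$
s'\ge c_3\rho\left(\frac{c_1}{2T}\right)^{1/(t-h)}r_j\ge2r_{j+1},
\qquad
m(B(y',s'))\ge\frac{c_3T}2(s')^h.
$$
Every $z\in B(y',s')$ therefore satisfies $m(B(z,2s'))\ge c_4T(2s')^h$. As $2s'\in[r_l,\rho]$, such a point is not in $Z$. Thus $\dist(y',Z)\ge2r_{j+1}$, and the ball $B(y',r_{j+1})$ proves the claim.

Let $\mu_j=m(B(Z,r_j))$, and let $Z_j$ be a maximal $2r_j$-separated subset of $Z$. The balls $B(x,3r_j)$ with $x\in Z_j$ cover $B(Z,r_j)$, and $3r_j\le\rho$. Hence
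$$
\mu_j\le9Tr_j^h\,\#Z_j.
$$
The balls $B(x,r_j)$ with $x\in Z_j$ are disjoint. For $j<l$, the claim and \eqref{e:lower} give
$$
\mu_j-\mu_{j+1}\ge c_2r_{j+1}^h\,\#Z_j\ge\frac{c_2\rho^{2h}}{9T}\mu_j\ge\rho^5\mu_j.
$$
It follows that
\begin{equation}\label{e:Z}
c_2r_l^h\,\#Z_l\le\mu_l\le(1-\rho^5)^{l-1}\le e^{-1/(2\rho)}\le1/T.
\end{equation}

We now cover $J$. Since $\log(1/r_l)\le\rho^{-7}$, Corollary~\ref{c:theta}(a) gives
$$
g(r)\le r^h\Theta(\rho^7)\le CTr^h\qquad(r_l\le r\le1/e).
$$
The balls $B(x,2r_l)$ with $x\in Z_l$ cover $Z$, and $g(4r_l)\,\#Z_l\le C$ by \eqref{e:Z}.

Each point of $J\setminus Z$ is the center of a ball of some radius $r\in[r_l,\rho]$ and of measure at least $c_4Tr^h$. By the $5r$-covering theorem, there are disjoint balls $B(x_i,u_i)$ of this kind such that the balls $B(x_i,5u_i)$ cover $J\setminus Z$. For them,
$$
\sum_ig(10u_i)\le C\sum_iTu_i^h\le C\sum_im(B(x_i,u_i))\le C.
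$$
We have covered $J$ by sets of diameter at most $10\rho$, with a bound on the sum that does not depend on $\rho$. Let $\rho\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:haus}]
Lemmas~\ref{l:pos} and~\ref{l:fin} give $0<\Hm^g(J)<\infty$. By Corollary~\ref{c:theta}(b), a $u$-Lipschitz map multiplies $\Hm^g$ by at most $u^h$. As in the proof of Theorem~\ref{t:pack}, the measure $\Hm^g|_J/\Hm^g(J)$ is $h$-conformal, and so it equals $m$.
\end{proof}

The next theorem completes the proof of Theorem~\ref{t:main}.

\begin{thm}\label{t:char}
Under Assumption {\rm(}$\ast${\rm)}, the following are equivalent.
\begin{itemize}
\item[(1)] $f$ is semi-hyperbolic.
\item[(2)] $\Hm^h(J)>0$.
\item[(3)] $J$ is Ahlfors regular.
\item[(4)] $J$ is porous.
\item[(5)] $\Theta$ is bounded.
\end{itemize}
\end{thm}

\begin{proof}
The implication (1)$\Rightarrow$(2) is Urba\'nski's theorem \cite{U1}.

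If $\Theta$ is unbounded, then $g(r)/r^h\to\infty$, and Lemma~\ref{l:fin} gives $\Hm^h(J)=0$. So (2)$\Rightarrow$(5). By \eqref{e:lower}, (5)$\Rightarrow$(3). The Assouad dimension of an Ahlfors regular set equals its Hausdorff dimension, and $h<2$. So (3)$\Rightarrow$(4) by Fact~\ref{f:porous}.

Assume (4). By Fact~\ref{f:porous}, there are $t'\in(0,2)$ and $Q'\geq1$ such that no ball is $(t',Q')$-crowded. Let $k_0'$, $\tau'$ and $N_0'$ be the constants of Corollary~\ref{c:dich} for this pair. Choose $s\le\delta$ with $e^\alpha(s/\delta)^{\alpha/\beta}<\tau'$.

Let $x\in J$ and $n\ge k_0'$. Let $r$ be the distance from $x$ to the boundary of $\Comp(x,f^n,\delta)$, so that $M_n(x,r)=\delta$. Put $\ell=n-k_0'$. By Corollary~\ref{c:dich}(a), $f^\ell$ has degree at most $N_0'$ on $\Comp(x,f^\ell,\tau')$. By Lemma~\ref{l:basic}(c), this set contains $\Comp(x,f^n,s)$. So $f^n$ has degree at most $N_0'd^{k_0'}$ on $\Comp(x,f^n,s)$. The same bound is trivial for $n<k_0'$, and (1) follows.
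\end{proof}

\section{Examples}\label{s:ex}

We close by applying Theorem~\ref{t:main} to typical non-hyperbolic polynomials.

\begin{ex}
Let $d\ge2$. For almost every polynomial of degree $d$ with respect to the bifurcation measure, the TCE condition holds and the orbit of each finite critical point is dense in $J$ {\rm(\cite[Theorem 10 and Corollary 11]{DF})}. For $d=2$ this measure is harmonic measure on the boundary of the Mandelbrot set; see also {\rm\cite{GSw,Sm}}. Such polynomials have recurrent critical points in $J$. Hence
$$
\Hm^h(J)=0,\qquad 0<\Pm^h(J)<\infty,\qquad 0<\Hm^g(J)<\infty.
$$
Moreover, $J$ is not porous, although it is mean porous by {\rm\cite{PR,PU}}.
\end{ex}

When the recurrence is at most polynomial, $g$ is extremely close to $r^h$. Let $\log^*u$ be the number of times the logarithm must be applied to $u$ to obtain a number at most $1$.

\begin{prop}\label{p:logstar}
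In addition to Assumption {\rm(}$\ast${\rm)}, suppose that there is $a>0$ such that $|f^k(c)-c|\ge k^{-a}$ for all $c\in\Crit$ and all large $k$. Then, for $x\in J$ and $0<r\le1/e$,
$$
m(B(x,r))\le Cg(r)\quad\text{and}\quad g(r)\le r^h\,C^{\log^*(1/r)}.
$$
\end{prop}

\begin{proof}
Let $r$ be small. Put $N=d^{\#\Crit}$, $b=2a\beta/\alpha$ and $s=(\log(1/r))^{-b}$. Let $n$ be the largest integer with $M=M_n(x,r)\le s/L_N$. By Lemma~\ref{l:basic},
$$
n\le\alpha^{-1}\log(1/r),\qquad M\ge e^{-\beta}s/L_N\ge s^2.
$$
Let $W_j=\Comp(f^j(x),f^{n-j},s)$. If a critical point belonged to both $W_i$ and $W_j$, with $i<j$, then \eqref{e:return} and the hypothesis would give $j-i\ge C^{-1}(\log(1/r))^2>n$. This is impossible. So $f^n$ has degree at most $N$ on $W_0$. By Corollary~\ref{c:theta}(c) and (a),
$$
m(B(x,r))\le Cr^h\Theta(s^2)\le Cg(r).
$$
Enlarging $C$, we get this bound for all $r\le1/e$. It follows that
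$$
\Theta(\rho)\le C\,\Theta\bigl(1/\log(1/\rho)\bigr)\qquad(\rho\le1/e).
$$
Iterating this inequality gives the second estimate.
\end{proof}

\begin{ex}
Let $f(z)=z^2+\lambda$ with $\lambda\in[-2,1/4]$. By {\rm\cite{AM}}, for Lebesgue almost every $\lambda$ for which $f$ has no attracting cycle in $\C$, the map $f$ is Collet--Eckmann and
$$
\limsup_{k\to\infty}\frac{-\log|f^k(0)|}{\log k}=1.
$$
So the critical point is recurrent, and Proposition~\ref{p:logstar} applies. Thus $\Hm^h(J)=0$ and $0<\Pm^h(J)<\infty$. On the other hand, $\Hm^\phi(J)=\infty$ for every gauge of the form
$$
\phi(r)=r^h\log\log\cdots\log(1/r),
$$
however many logarithms are taken.
\end{ex}

\end{document}
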